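\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{{\rm Per}_\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Entire minimal graphs for the fractional perimeter]{Non-flat entire graphs\\ minimizing the fractional perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bernstein property fails for nonlocal minimal surfaces of every order. For each $\sigma\in(0,1)$ and $n\ge28$ there is a smooth non-affine function on $\R^n$ whose subgraph minimizes the $\sigma$-perimeter in every ball of $\R^{n+1}$. For $\sigma$ close to $1$, such a function exists if and only if $n\ge 8$. The proof uses a blow-up argument, a Liouville theorem for odd minimizers, and an explicit subsolution which is the same for all $\sigma$.
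\end{abstract}

\maketitle

\section{Introduction}

Fix $\sigma\in(0,1)$. The fractional perimeter of a set $E\subset\R^N$ in an open set $\Om$, introduced in \cite{crs}, is
$$\Per(E,\Om):=L(E\cap\Om,E^c)+L(E\setminus\Om,\Om\setminus E),\qquad L(A,B):=\int_{A\times B}\frac{dX\,dY}{|X-Y|^{N+\sigma}}.$$
We call $E$ \emph{$\sigma$-minimal} in $\Om$ if, for every $\Om'\Subset\Om$, the quantity $\Per(E,\Om')$ is finite and least among the sets that agree with $E$ outside $\Om'$.

Caffarelli, Savin and Valdinoci \cite{csv} studied the free boundary problem for
\begin{equation}\label{J}
J(u,E):=\int_\Om|\nabla u|^2+\Per(E,\Om),\qquad u\ge0\mbox{ in }E,\quad u\le0\mbox{ in }E^c .
\end{equation}
Their regularity theory, like that of \cite{crs}, depends on knowing which global minimizers are flat. A pair $(0,E)$ minimizes $J$ exactly when $E$ is $\sigma$-minimal, so the first rigidity questions concern the perimeter term alone. This paper is about one of them, the nonlocal Bernstein problem: if the subgraph
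$$E_f:=\{(x,t)\in\R^n\times\R:\ t<f(x)\}$$
of a function $f:\R^n\to\R$ is $\sigma$-minimal in $\R^{n+1}$, must $f$ be affine?

For the classical perimeter the answer is yes if $n\le7$, and Bombieri, De Giorgi and Giusti \cite{bdg} showed that it is no if $n\ge8$. For the fractional perimeter, Figalli and Valdinoci \cite{fv} proved that the answer is yes whenever $\R^n$ contains no singular $\sigma$-minimal cone. This covers $n\le2$ by \cite{sv}, $n=3$ by \cite{th}, and $n\le7$ for $\sigma$ close to $1$ by \cite{cv}. Flatness in all dimensions is known under additional bounds on $f$ or its derivatives, see \cite{cfl}. To our knowledge, no counterexample has been given for any $n$ or $\sigma$. Our first result gives one for every $\sigma$, in a dimension that does not depend on $\sigma$.

\begin{theorem}\label{T1}
Let $\sigma\in(0,1)$ and $n\ge28$. There is a non-affine function $f\in C^\infty(\R^n)$ such that $E_f$ is $\sigma$-minimal in $\R^{n+1}$.
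\end{theorem}

For $\sigma$ close to $1$ we obtain the exact range of dimensions.

\begin{theorem}\label{T2}
There is $\sigma_0\in(0,1)$ such that, for $\sigma\in(\sigma_0,1)$, a non-affine function $f\in C^\infty(\R^n)$ with $E_f$ $\sigma$-minimal in $\R^{n+1}$ exists if and only if $n\ge8$.
\end{theorem}

The new part of Theorem \ref{T2} is existence. We do not expect the number $28$ in Theorem \ref{T1} to be optimal, and we do not determine the least dimension for general $\sigma$.

The examples are built for $n=2m$, with $m=14$ and $m=4$ respectively, around the Simons cone
$$\C:=\{x=(x',x'')\in\R^m\times\R^m:\ |x'|>|x''|\}.$$
The function $f$ depends only on $|x'|$ and $|x''|$, it changes sign when these are exchanged, and $R^{-1}E_f\to\C\times\R$ as $R\to\infty$.

Nonlocal cones of this type were first studied in \cite{dpw}, and $\C$ is stable for all $\sigma$ when $2m\ge14$ by \cite{fs1}. Singular minimizing cones were found recently by Novaga and Paolini \cite{np} (the Simons cone, for $\sigma$ close to $1$) and by Palatucci \cite{pa} (a Lawson cone in $\R^7$). We do not use these results, since the minimality of $\C$ in our two cases comes out of the construction. As $|x'|^2-|x''|^2$ is harmonic, the pair $(|x'|^2-|x''|^2,\C)$ then minimizes \eqref{J}. Hence the singular set in \cite[Theorem 1.2]{csv} can be nonempty with both phases present.

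A minimizing cone does not by itself give a graph. In \cite{bdg} the graph is trapped between a subsolution and a supersolution whose growth matches the decay of the Jacobi fields on $\C$. In the nonlocal setting this decay rate is not explicit. We avoid it by blowing up solutions of the Dirichlet problem, in the spirit of Simon \cite{si}. The difficulty is that the limit could take the values $\pm\infty$. We exclude this by a Liouville theorem, Proposition \ref{liou}, which is related to the classical result of \cite{es}. It needs only two homogeneous barriers whose degrees differ by less than one.

For Theorem \ref{T1} the main barrier is $|x'|^k-|x''|^k$, which for $k=4$ is the function used in \cite{dp} for the classical perimeter. We write the kernel as a superposition of Gaussians and show that the curvature of the graph of this barrier has the right sign for each Gaussian separately. This is why the dimension is independent of $\sigma$.

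In Section 2 we recall some known results and state the estimates for the barriers, whose proofs are given in Section 6. Section 3 contains a comparison principle for odd sets, and Section 4 the Liouville theorem. Theorems \ref{T1} and \ref{T2} are proved in Section 5.

\section{Estimates for the barriers}

Inclusions between sets are understood up to null sets. We write $\overline E$ for the support of $\chi_E$ and $\p E:=\overline E\cap\overline{E^c}$. The $\sigma$-curvature of $E\subset\R^N$ at $X\in\p E$ is the principal value
$$\kappa_E(X):=\int_{\R^N}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{N+\sigma}}\,dY .$$
It exists in $[-\infty,\infty)$ if $E$ has an interior tangent ball at $X$.

If $E$ is $\sigma$-minimal in $\Om$ and $A\subset E^c$, $A\Subset\Om$, then comparison with $E\cup A$ gives
\begin{equation}\label{super}
L(A,E)\le L(A,E^c\setminus A).
\end{equation}
When $\Om=B_R\times\R$, inequality \eqref{super} holds for every bounded $A\subset E^c\cap\Om$. Indeed, we can apply it to $A_r:=A\cap(B_r\times\R)$ and let $r\uparrow R$, since $L(A_r,A\setminus A_r)\le C(R-r)^{1-\sigma}$.

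We use the following known results.

\begin{enumerate}
\item[(K1)] A $\sigma$-minimal set and its complement have density at least $c(N,\sigma)$ in all balls of the domain centered on the boundary of the set. Sets that are $\sigma$-minimal in domains exhausting $\R^N$ converge in $L^1_{\rm loc}$, along a subsequence, to a set that is $\sigma$-minimal in $\R^N$. Their boundaries converge locally in Hausdorff distance \cite{crs}.

\item[(K2)] Where the limit boundary in (K1) is smooth, the convergence is locally in $C^j$ for every $j$. This is the flatness theorem of \cite{crs} combined with the estimates of \cite{bfv}.

\item[(K3)] If \eqref{super} holds for all $A\subset E^c$ in a neighborhood of $X\in\p E$, and $E$ has an interior tangent ball at $X$, then $\kappa_E(X)\ge0$ \cite[Theorem 5.1]{crs}.

\item[(K4)] A set $E$ is $\sigma$-minimal in $\R^N$ if and only if $E\times\R$ is $\sigma$-minimal in $\R^{N+1}$. The blow-down limits of such a set are cones, and if one of them is a half-space then so is $E$ \cite{crs,fv}.

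\item[(K5)] If $E_1\subset E_2$ are $\sigma$-minimal in $\R^N$ and $\p E_1\cap\p E_2\ne\emptyset$, then $E_1=E_2$ \cite{dsv2}.

\item[(K6)] For $v\in C(\R^n)$ there is exactly one $\sigma$-minimal set in $B_1\times\R$ that equals $E_v$ outside $B_1\times\R$. It is the subgraph of a function that is bounded in $B_1$ \cite{dsv1,cl}.

\item[(K7)] If $f:\R^n\to\R$ is locally bounded and $E_f$ is $\sigma$-minimal in $B_R\times\R$, then $f\in C^\infty(B_R)$ \cite{cc}.
\end{enumerate}

From now on $n=2m$, and points of $\R^{n+1}$ are written $X=(x,t)$. We set
$$x^*:=(x'',x'),\qquad X^*:=(x^*,-t),\qquad d(x):=(|x'|-|x''|)/\sqrt2 .$$
Thus $d$ is the signed distance to $\p\C$. A set or a function is \emph{invariant} if it is preserved by the action of $O(m)\times O(m)$ on $x$. A function $v$ on $\R^n$ is \emph{odd} if $v(x^*)=-v(x)$.

Let $G_\tau$ be the centered Gaussian density of covariance $\tau\,{\rm Id}$, in any dimension. In $\R^N$ we have
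\begin{equation}\label{sub}
|Y|^{-N-\sigma}=c_{N,\sigma}\int_0^\infty G_\tau(Y)\,\tau^{-1-\sigma/2}\,d\tau .
\end{equation}
For a subgraph, integration in the last variable gives
\begin{equation}\label{gg}
G_\tau*(\chi_{E_v}-\chi_{E_v^c})(x,t)=\int_{\R^n}G_\tau(x-y)\,\Psi_\tau(v(y)-t)\,dy,\qquad\Psi_\tau(z):=\int_{-z}^zG_\tau .
\end{equation}

Let $I(z)=I_m(z)$ be the average of $e^{z\omega_1}$ over $\omega\in S^{m-1}$. This normalized Bessel function satisfies
\begin{equation}\label{bes}
I_m(z)=\prod_{i\ge1}\Big(1+\frac{z^2}{j_i^2}\Big),\qquad I_m''+\frac{m-1}zI_m'=I_m,\qquad I_m'(z)=\frac zm\,I_{m+2}(z),
\end{equation}
where the $j_i$ are the positive zeros of the Bessel function of order $m/2-1$. The average of $G_\tau(x-\cdot)$ over the orbit of $y$ is
$$\bar G_\tau(x,y)=(2\pi\tau)^{-m}e^{-(|x|^2+|y|^2)/(2\tau)}\,I(|x'||y'|/\tau)\,I(|x''||y''|/\tau).$$
By the product formula, $s\mapsto\log I(e^s)$ is convex. Therefore
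\begin{equation}\label{ker}
\bar G_\tau(x,y)\ge\bar G_\tau(x,y^*)\qquad\mbox{for }x,y\in\C .
\end{equation}
Kernel inequalities of this kind were used for odd solutions of semilinear equations in \cite{fs2}.

We now describe the barriers. For $j\ge2$ let
$$V_j(x):=(|x'|^2-|x''|^2)\,|x|^{j-2}.$$
We need an invariant odd function $W\in C^2(\R^n)$, homogeneous of degree $k$, and a function $V=V_l$, such that
\begin{equation}\label{deg}
2\le l<k<l+1\le4,\qquad 0<W\le|x|^k\ \mbox{ in }\C,\qquad W(e_1)=1 .
\end{equation}
We say that $(W,V)$ is a \emph{pair of barriers} if in addition:
\begin{enumerate}
\item[(B1)] $\kappa_{E_{\lambda W}}(x,\lambda W(x))\le0$ whenever $x\in\C$ and $\lambda|x|^{k-1}\ge1$;
\item[(B2)] $\kappa_{\{V>\eta\}}\ge0$ on $\{V=\eta\}\subset\R^n$, for every $\eta>0$.
\end{enumerate}

\begin{lemma}\label{L14}
Let $m=14$. Then $W=|x'|^{11/4}-|x''|^{11/4}$ and $V=V_2$ form a pair of barriers for every $\sigma\in(0,1)$.
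\end{lemma}

\begin{lemma}\label{L4}
Let $m=4$. Then $W=V_{16/5}$ and $V=V_{9/4}$ form a pair of barriers for all $\sigma$ close to $1$.
\end{lemma}

The gradient of $V_j$ does not vanish away from the origin. Hence the set $\{a\le V_j\le a+\eps\}$ has measure at most $C\eps$ in $B_1\setminus B_{1/2}$. Rescaling and summing over dyadic annuli, we find for $j<n$
\begin{equation}\label{vol}
|\{a\le V_j\le a+\eps\}\cap B_R|\le C\eps R^{n-j}\qquad\mbox{for all }a\in\R,\ \eps\ge 0,\ R>0 .
\end{equation}

The last estimate localizes (B2). Fix $\zeta\in C_0^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$.

\begin{lemma}\label{Lcut}
Assume {\rm(B2)}. For all small $\eps\ge0$ the set $F:=\{V>\eps\zeta\}$ has smooth boundary away from the origin, and
$$\kappa_F\ge-C\eps\qquad\mbox{on }(\p F\cap\overline B_2)\setminus\{0\},$$
with $C$ independent of $\eps$.
\end{lemma}

In Sections 3 and 4 we assume that $m\ge4$ and $\sigma$ are such that a pair of barriers exists.

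\section{A comparison principle for odd sets}

\begin{definition}
A set $E\subset\R^{n+1}$ is \emph{admissible} if it is invariant and
$$E^*=E^c,\qquad\C\times(-\infty,0)\subset E,\qquad E-he_{n+1}\subset E\quad\mbox{for all }h>0 .$$
\end{definition}

Admissibility is preserved by dilations and by $L^1_{\rm loc}$ limits. The first two conditions imply that $E\cap\{t>0\}\subset\C\times\R$, and that $\p\C\times\{0\}\subset\p E$.

\begin{lemma}\label{comp}
Let $E$ be admissible and $\sigma$-minimal in $B_R\times\R$, and let $\lambda\ge1$. If
$$\{x\in\C\setminus B_R,\ t<\lambda W(x)\}\subset E,$$
then $\{x\in\C,\ t<\lambda W(x)-1\}\subset E$.
\end{lemma}

\begin{proof}
Put $v:=\lambda W$ and $F_h:=\{x\in\C,\ 0<t<v(x)-h\}$. For large $h$ we have $F_h\subset E$. Let $h\ge1$ be the least number with this property, and assume by contradiction that $h>1$.

For $1<h'<h$ the set $F_{h'}\setminus F_h$ meets $\overline{E^c}$ over $\overline B_R$. Letting $h'\to h$, we find $X_0=(x_0,t_0)\in\overline{E^c}$ with
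$$|x_0|\le R,\qquad t_0=v(x_0)-h\ge0 .$$
In particular $v(x_0)>1$, so $x_0\in\C$ and $\lambda|x_0|^k>1$. Since $\lambda\ge1$, this gives $\lambda|x_0|^{k-1}\ge1$. By (B1),
\begin{equation}\label{c1}
\kappa_{E_{v-h}}(X_0)\le0 .
\end{equation}

Near $X_0$ the set $E$ contains $E_{v-h}$, so it has an interior tangent ball at $X_0$. Also, a small ball around $X_0$ lies in $\{x\in\C,\ t<v(x)\}$, so in this ball $E^c$ is contained in $B_R\times\R$. Thus \eqref{super} holds there, even if $|x_0|=R$, and (K3) gives
\begin{equation}\label{c2}
\kappa_E(X_0)\ge0 .
\end{equation}

Let $\tilde v$ be the odd function equal to $(v-h)^+$ in $\C$. Then $\tilde v\ge v-h$ in $\R^n$, and $D:=E_{\tilde v}\setminus E_{v-h}$ has positive measure. Let
$$A:=\big(E\cap(\C\times(0,\infty))\big)\setminus F_h .$$
Since $E^*=E^c$, we have
\begin{equation}\label{c3}
\chi_E=\chi_{E_{\tilde v}}+\chi_A-\chi_{A^*}=\chi_{E_{v-h}}+\chi_D+\chi_A-\chi_{A^*}.
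\end{equation}
The set $A$ is invariant, and $|t_0-t|\le|t_0+t|$ for $t>0$. Hence \eqref{sub} and \eqref{ker} give
$$\int_A|X_0-Y|^{-n-1-\sigma}\,dY\ge\int_{A^*}|X_0-Y|^{-n-1-\sigma}\,dY .$$
The right side is finite, because $A^*$ is at positive distance from $X_0$. Since $|D|>0$, \eqref{c3} gives $\kappa_E(X_0)<\kappa_{E_{v-h}}(X_0)$. This contradicts \eqref{c1} and \eqref{c2}.
\end{proof}

Let $f_\lambda$ be the solution of the Dirichlet problem (K6) with exterior datum $\lambda W$. It is smooth in $B_1$ by (K7), and it is invariant and odd by uniqueness.

\begin{lemma}\label{dir}
For $\lambda\ge1$ the set $E_{f_\lambda}$ is admissible, and $f_\lambda\ge\lambda W-1$ in $\C$.
\end{lemma}

\begin{proof}
Write $f=f_\lambda$ and $E=E_f$. By Lemma \ref{comp}, it is enough to show that $f\ge0$ in $\C$. Suppose that
$$A:=\{x\in\C,\ f(x)<t<0\}$$
has positive measure. For $T$ large we have $A=E^c\cap Q$, where $Q:=(\C\cap B_1)\times(-T,0)$. So \eqref{super} gives
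\begin{equation}\label{d1}
L(A,E)\le L(A,E^c\setminus A)\le L(Q,Q^c)<\infty .
\end{equation}

Let $L_\tau$ be defined as $L$, with the kernel $G_\tau$. For $(x,t)\in A$, let $v$ be equal to $\max\{f,t\}$ in $\C$ and to $f$ elsewhere. At a point $(y,t')$ we have
$$\chi_{E_v}-\chi_{E_v^c}=\chi_E-\chi_{E^c\setminus A}+\chi_A\sgn(t-t').$$
By antisymmetry, the last term contributes nothing when it is integrated against $G_\tau$ over $A\times A$. Hence, by \eqref{gg} and the symmetries of $f$, the difference $L_\tau(A,E)-L_\tau(A,E^c\setminus A)$ equals
$$\int_A\int_\C\Big[\bar G_\tau(x,y)\,\Psi_\tau\big((f(y)-t)^+\big)-\bar G_\tau(x,y^*)\,\Psi_\tau\big(f(y)+t\big)\Big]\,dy\,dx\,dt .$$
By \eqref{ker}, the integrand is at least
$$\bar G_\tau(x,y^*)\big[\Psi_\tau(f(y)-t)-\Psi_\tau(f(y)+t)\big],$$
which is positive because $t<0$. Integrating in $\tau$ as in \eqref{sub}, we contradict \eqref{d1}.
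\end{proof}

By Lemma \ref{dir}, the sets $\lambda^{1/(2k)}E_{f_\lambda}$ contain $\{x\in\C,\ t<\lambda^{1/(2k)}(\lambda^{1/2}W-1)\}$. Since they are admissible, they converge to $\C\times\R$ as $\lambda\to\infty$. From (K1) and (K4) we obtain that
\begin{equation}\label{cone}
\C\mbox{ is $\sigma$-minimal in }\R^n .
\end{equation}

\section{A Liouville theorem}

We first estimate how fast a $\sigma$-minimal subset of $\C$ approaches the cone.

\begin{lemma}\label{decay}
Let $P\subset\C$ be $\sigma$-minimal in $\R^n$, with $|P|>0$. Then, for all large $R$,
$$|(\C\setminus P)\cap B_R|\le CR^{n-l},$$
where $C$ may depend on $P$.
\end{lemma}

\begin{proof}
We may assume $P\ne\C$. Then $0\notin\overline P$, by \eqref{cone} and (K5). Fix $p_0\in\overline P$ and take $R>|p_0|$. Let $\eta\ge0$ be the largest number such that
$$V(x)\ge\eta\,\zeta(x/R)\qquad\mbox{on }\overline P .$$
Then $\eta\le V(p_0)$. For $\eta'>\eta$ the inequality fails at some point of $\overline P$, which must lie in $B_{2R}$ because $V\ge0$ on $\overline P$. Letting $\eta'\to\eta$, we find a point $p\in\overline P\cap\overline B_{2R}$ where equality holds.

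Let $F:=\{V>\eta\,\zeta(\cdot/R)\}$. For large $R$, Lemma \ref{Lcut} applies to $R^{-1}F$ with $\eps=\eta R^{-l}$. It shows that $\p F$ is smooth near $p$ and that
$$\kappa_F(p)\ge-C\eta R^{-l-\sigma}.$$
We have $P\subset F$, so (K3) applies to $P^c$ at $p$. It gives
$$0\ge\kappa_P(p)=\kappa_F(p)+2\int_{F\setminus P}\frac{dy}{|y-p|^{n+\sigma}}\ge-C\eta R^{-l-\sigma}+cR^{-n-\sigma}|(F\setminus P)\cap B_R| .$$
Hence $|(F\setminus P)\cap B_R|\le C\eta R^{n-l}$. The same bound holds for $\C\setminus F\subset\{0\le V\le\eta\}$, by \eqref{vol}.
\end{proof}

\begin{prop}\label{liou}
Let $E$ be admissible and $\sigma$-minimal in $\R^{n+1}$. Then either $E=\C\times\R$, or $E=E_f$ for some $f\in C^\infty(\R^n)$.
\end{prop}

\begin{proof}
As $h\to\infty$, the sets $E-he_{n+1}$ decrease to a cylinder $P\times\R$ with $P\subset\C$. By (K1) and (K4), $P$ is $\sigma$-minimal in $\R^n$.

Suppose first that $|P|=0$. By the density estimate, for each $R$ there is $T$ such that $E$ does not meet $B_R\times(T,\infty)$. Since $E^*=E^c$, we also have $B_R\times(-\infty,-T)\subset E$. Thus $E$ is the subgraph of a locally bounded function, which is smooth by (K7).

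Suppose now that $|P|>0$. We will show that $E=\C\times\R$. We have
$$P\times\R\subset E\subset(P^*)^c\times\R .$$
By Lemma \ref{decay}, for large $R$ and every $h\in\R$,
\begin{equation}\label{L1}
\big|\big((R^{-1}E)\,\triangle\,(\C\times\R)\big)\cap\big(B_4\times(h-1,h+1)\big)\big|\le CR^{-l}.
\end{equation}
The same holds with any fixed ball in place of $B_4$. So $R^{-1}E-he_{n+1}\to\C\times\R$ as $R\to\infty$, uniformly in $h$.

Since $k-1<l$, we can fix an integer $j$ such that
$$l\vartheta>k-1,\qquad\mbox{where }\vartheta:=\frac{j-1}{j+n}.$$
Let $\Gamma:=\{\xi\in\p\C:\ 1/3<|\xi|<3\}$. By (K1) and (K2), for large $R$ the boundary of $R^{-1}E$ coincides in $\{1/2<|x|<2\}$ with a normal graph
$$\big\{\big(\xi+w(\xi,t)\nabla d(\xi),\,t\big):\ (\xi,t)\in\Gamma\times\R\big\}\subset\p(R^{-1}E),$$
where the $C^j$ norm of $w$ is small. By \eqref{L1}, the $L^1$ norm of $w$ on each set $\Gamma\times(h-1,h+1)$ is at most $CR^{-l}$. These sets have dimension $n$, so interpolation between $L^1$ and $C^j$ gives
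$$\|\nabla w\|_{L^\infty(\Gamma\times\R)}\le CR^{-l\vartheta}.$$
Moreover $w(\xi,0)=0$, because $\p\C\times\{0\}\subset\p E$. Therefore $|w(\xi,t)|\le CR^{-l\vartheta}|t|$.

Scaling back, we have $|d(x)|\le C|x|^{-l\vartheta}|t|$ for all $(x,t)\in\p E$ with $|x|$ large. Since $|W(x)|\le C|d(x)|\,|x|^{k-1}$, at these points
$$|W(x)|\le C|x|^{k-1-l\vartheta}\,|t| .$$
The exponent is negative. So for each $\lambda\ge1$ there is $R_\lambda$ such that
\begin{equation}\label{far}
\lambda|W(x)|\le|t|\qquad\mbox{on }\p E\cap\{|x|\ge R_\lambda\}.
\end{equation}

Let $x\in\C\setminus B_{R_\lambda}$. The points $(x,t)$ with $t<0$ are interior to $E$, and by \eqref{far} those with $0\le t<\lambda W(x)$ are not on $\p E$. Hence all of them are interior to $E$. Lemma \ref{comp} now gives
$$\{x\in\C,\ t<\lambda W(x)-1\}\subset E .$$
Letting $\lambda\to\infty$ we get $\C\times\R\subset E$. Equality follows from $E^*=E^c$.
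\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Take $m=14$ with $\sigma$ arbitrary, or $m=4$ with $\sigma$ close to $1$. By Lemmas \ref{L14} and \ref{L4}, a pair of barriers exists.

Let $\lambda>2$. The function $f_\lambda$ is smooth in $B_1$, invariant and odd, so $f_\lambda(0)=0$ and $\nabla f_\lambda(0)=0$. Thus $f_\lambda(re_1)<r$ for small $r>0$. For $r=(2/\lambda)^{1/k}$, on the other hand, Lemma \ref{dir} gives
$$f_\lambda(re_1)\ge\lambda r^k-1=1>r .$$
Hence there is $r_\lambda\in(0,(2/\lambda)^{1/k})$ with $f_\lambda(r_\lambda e_1)=r_\lambda$.

The sets $r_\lambda^{-1}E_{f_\lambda}$ are admissible and $\sigma$-minimal in $B_{1/r_\lambda}\times\R$, and their boundaries contain $(e_1,1)$. Let $\lambda\to\infty$. By (K1), a subsequence converges to an admissible set $E$ that is $\sigma$-minimal in $\R^{n+1}$, with $(e_1,1)\in\p E$.

The point $(e_1,1)$ is interior to $\C\times\R$, so $E\ne\C\times\R$. By Proposition \ref{liou}, $E=E_f$ for a smooth function $f$. This function is invariant and odd, and therefore
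$$f(e_1)=f(-e_1)=1,\qquad f(0)=0 .$$
So $f$ is not affine.

By (K4), adding variables on which $f$ does not depend gives examples in all dimensions $n\ge2m$. This proves Theorem \ref{T1} and the existence part of Theorem \ref{T2}. Nonexistence for $n\le7$ and $\sigma$ close to $1$ is the result of \cite{fv,cv} recalled in the Introduction.\qed

\medskip

We also verify the description of $E_f$ at infinity. Any blow-down limit of $E_f$ is an admissible $\sigma$-minimal cone. If it were the subgraph of a smooth function, it would be a half-space, and $f$ would be affine by (K4). So Proposition \ref{liou} shows that $R^{-1}E_f\to\C\times\R$.

\section{Proofs of Lemmas \ref{L14} - \ref{Lcut}}

If $\p E$ is $C^2$ near $X$, we may subtract the tangent half-space and use \eqref{sub} and Fubini's theorem. This gives
\begin{equation}\label{kg}
\kappa_E(X)=-c_{N,\sigma}\int_0^\infty G_\tau*(\chi_E-\chi_{E^c})(X)\,\tau^{-1-\sigma/2}\,d\tau .
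\end{equation}
For Lemma \ref{L14} we show that the integrand has a sign for every $\tau$. We need two preliminary lemmas.

We say that a function $g\ge0$ on $\R$ \emph{leans right at $y_0$} if
$$g(y_0+s)\ge g(y_0-s)\qquad\mbox{for all }s>0 .$$
This property is preserved by products, and it implies $\int(y-y_0)g(y)\,dy\ge0$. It is also preserved by convolution with an even function $\varphi\ge0$ that is nonincreasing on $(0,\infty)$, since
\begin{multline*}
(g*\varphi)(y_0+s)-(g*\varphi)(y_0-s)\\=\int_0^\infty\big(g(y_0+y)-g(y_0-y)\big)\big(\varphi(y-s)-\varphi(y+s)\big)\,dy .
\end{multline*}

\begin{lemma}\label{lean}
Let $2<k<m$, $a>0$ and $\nu\in\{m,m+2\}$. Define
$$g_{a,\nu}(r^k):=r^{m-k}e^{-r^2/2}I_\nu(ar)\quad\mbox{for }r>0,\qquad g_{a,\nu}:=0\quad\mbox{on }(-\infty,0].$$
Then $g_{a,\nu}$ leans right at $r^k$ provided that
\begin{equation}\label{mode}
m-k+z\,(\log I_\nu)'(z)\ge r^2,\qquad z:=ar .
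\end{equation}
\end{lemma}

\begin{proof}
Write $g=g_{a,\nu}$ and $y_0=r^k$. By the product formula \eqref{bes} for $I_\nu$,
$$(\log g)'(y)=\frac1k\,y^{2/k-1}H(y),\qquad H(y):=\frac{m-k}{q}-1+\sum_i\frac{2a^2}{a^2q+j_i^2},\qquad q:=y^{2/k}.$$
The function $H$ is convex and decreasing in $q$, and $q$ is concave and increasing in $y$. So $H$ is convex and decreasing in $y$. Condition \eqref{mode} says that $H(y_0)\ge0$. Thus, for $0<s<y_0$,
$$H(y_0-s)\ge0,\qquad H(y_0+s)\ge-H(y_0-s).$$
Since the factor $y^{2/k-1}$ is decreasing, we get
$$(\log g)'(y_0+s)+(\log g)'(y_0-s)\ge0 .$$
Integration in $s$ gives $g(y_0+s)\ge g(y_0-s)$. For $s\ge y_0$ this inequality is trivial.
\end{proof}

The next lemma is the main estimate of the paper. We write $\Ex$ for expectation.

\begin{lemma}\label{key}
Assume that $k>2$ and
\begin{equation}\label{mk}
m-1\ge\frac{2k(k-1)}{k-2}.
\end{equation}
Let $Z'$, $Z''$ be independent standard Gaussian vectors in $\R^m$, and set
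$$D'_a:=|ae_1+Z'|^k-a^k,\qquad D''_b:=|be_1+Z''|^k-b^k .$$
Let $\Psi\in C^1(\R)$ satisfy $\Psi(-z)=-\Psi(z)$, with $\Psi'$ nonnegative and nonincreasing on $(0,\infty)$. Then
$$\Ex\,\Psi(D'_a-D''_b)\ge0\qquad\mbox{for }a\ge b\ge0 .$$
\end{lemma}

\begin{proof}
The expectation vanishes for $b=a$. It suffices to show that its derivative in $b$ is nonpositive for $0<b\le a$.

Let $\varrho:=I_m'/I_m$. This is the mean of $\omega_1$ for the probability measure on $S^{m-1}$ with density proportional to $e^{z\omega_1}$, and $\varrho'$ is the corresponding variance. So $0<\varrho<1$ and $\varrho'\ge0$ on $(0,\infty)$. By \eqref{bes},
\begin{equation}\label{ml}
\frac{\varrho(z)}z=\sum_i\frac2{z^2+j_i^2}.
\end{equation}
This is decreasing, so $z\varrho'\le\varrho$. The differential equation in \eqref{bes} now reads
\begin{equation}\label{ric}
z(1-\varrho^2)=\mu\varrho,\qquad\mbox{where }\mu(z):=m-1+\frac{z\varrho'}\varrho\in[m-1,m].
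\end{equation}

\smallskip\noindent{\it Step 1: the derivative.}
Let $R:=|be_1+Z''|$. The conditional mean of $\p_bR$ given $R$ is $\varrho(bR)$. Hence, with $\psi(y):=\Ex\,\Psi'(D'_a-y)$,
$$-\p_b\,\Ex\,\Psi(D'_a-D''_b)=k\,\Ex\Big[\psi(R^k-b^k)\big(R^{k-1}\varrho(bR)-b^{k-1}\big)\Big].$$
For $y=r^k$ and $z=br$ we write
$$r^{k-1}\varrho(br)-b^{k-1}=b\,\frac{\varrho(z)}z\,\beta(y),\qquad\beta(y):=y-b^{k-2}\frac z{\varrho(z)}.$$
The density of $R^k$ is a multiple of $g_{b,m}$, and $I_m\varrho/z=I_{m+2}/m$. So, for some $c>0$,
$$-\p_b\,\Ex\,\Psi(D'_a-D''_b)=c\int_0^\infty\beta(y)\,\psi(y-b^k)\,g_{b,m+2}(y)\,dy .$$

By \eqref{ml}, $z/\varrho(z)$ is the reciprocal of a sum of reciprocals of positive affine functions of $z^2$. It is therefore concave and increasing in $z^2=b^2y^{2/k}$, and so $\beta$ is convex. Also $\beta(0+)<0$ and $\beta(\infty)=\infty$. Hence $\beta$ has a unique zero $y_*=r_*^k$, and $\beta(y)\ge\beta'(y_*)(y-y_*)$ with $\beta'(y_*)>0$. It remains to show that both $g_{b,m+2}$ and $\psi(\cdot-b^k)$ lean right at $y_*$.

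\smallskip\noindent{\it Step 2: the factor $g_{b,m+2}$.}
Put $v:=b/r_*$ and $z:=br_*=vr_*^2$. The equation $\beta(y_*)=0$ means that $\varrho(z)=v^{k-1}$, so $v<1$. From \eqref{ric},
\begin{equation}\label{rs}
r_*^2=\mu\,\frac{v^{k-2}}{1-v^{2k-2}}.
\end{equation}
Let $\gamma:=\frac{k-2}{2k-2}\in(0,1)$. Using $1-s^\gamma\ge\gamma(1-s)$ with $s=v^{2k-2}$, we obtain
$$r_*^2-z\varrho=r_*^2(1-v^k)=\mu\Big(1-\frac{1-v^{k-2}}{1-v^{2k-2}}\Big)\le\mu(1-\gamma).$$
Since $I_{m+2}=mI_m\varrho/z$, we have $z(\log I_{m+2})'=z\varrho+\mu-m$. Therefore
$$m-k+z(\log I_{m+2})'(z)-r_*^2\ge\mu\gamma-k\ge(m-1)\gamma-k\ge0,$$
by \eqref{mk}. By Lemma \ref{lean}, $g_{b,m+2}$ leans right at $y_*$.

\smallskip\noindent{\it Step 3: the factor $\psi$.}
By \eqref{rs}, the convexity of $\sinh$ on $(0,\infty)$, and \eqref{mk},
$$r_*^2-b^2=\mu\,\frac{v^{-1}-v}{v^{1-k}-v^{k-1}}\le\frac m{k-1}\le m-2k .$$
Define $r$ by $r^k-a^k=y_*-b^k$. Since $a\ge b$ and $y\mapsto y^{2/k}$ is concave,
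\begin{equation}\label{r1}
r^2-a^2\le r_*^2-b^2\le m-2k .
\end{equation}
We claim that \eqref{mode} holds with $\nu=m$ and $z=ar$. Otherwise $0<z\varrho(z)<r^2-m+k$, and \eqref{ric} gives
$$a^2r^2=z\varrho\,(z\varrho+\mu)<(r^2-m+k)(r^2+k)<r^2(r^2-m+2k).$$
This contradicts \eqref{r1}.

So $g_{a,m}$ leans right at $r^k$. Equivalently, the density of $D'_a$ leans right at $y_*-b^k$. The function $\psi$ is the convolution of this density with $\Psi'$, so it has the same property.
\end{proof}

\noindent{\it Proof of Lemma \ref{L14}.}
For $k=11/4$ the right side of \eqref{mk} equals $77/6<13$, so Lemma \ref{key} applies with $m=14$. The conditions \eqref{deg} hold with $l=2$.

Fix $x\in\C$ and $\tau>0$, and put $a:=|x'|/\sqrt\tau$, $b:=|x''|/\sqrt\tau$. By \eqref{gg}, for any $\lambda>0$ and $E=E_{\lambda W}$,
$$G_\tau*(\chi_E-\chi_{E^c})(x,\lambda W(x))=\Ex\,\Psi_\tau\big(\lambda\tau^{k/2}(D'_a-D''_b)\big).$$
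This is nonnegative by Lemma \ref{key}, so (B1) follows from \eqref{kg}.

For (B2), by \eqref{kg} it suffices to show that $\Ex\sgn S\le0$, where
$$S:=|ae_1+Z'|^2-|be_1+Z''|^2-(a^2-b^2).$$
From $\Ex\,e^{i\xi|ae_1+Z'|^2}=(1-2i\xi)^{-m/2}\exp\big(i\xi a^2/(1-2i\xi)\big)$ we get $\Ex\,e^{i\xi S}=A(\xi)e^{-i\phi(\xi)}$, with
$$A(\xi)=(1+4\xi^2)^{-m/2}\exp\Big(-\frac{2\xi^2(a^2+b^2)}{1+4\xi^2}\Big),\qquad\phi(\xi)=(a^2-b^2)\frac{4\xi^3}{1+4\xi^2}.$$
The function $\phi$ increases from $0$ to $\infty$. By Fourier inversion,
$$\Ex\sgn S=-\frac2\pi\int_0^\infty A(\xi)\sin\phi(\xi)\,\frac{d\xi}\xi=-\frac2\pi\int_0^\infty\frac{A}{\xi\phi'}\,\sin\phi\,d\phi .$$
The function $A$ is decreasing. The function $\xi\phi'$ is increasing, because with $s=4\xi^2$
$$\xi\,\frac d{d\xi}\log(\xi\phi')=\frac{s^2+2s+9}{(1+s)(3+s)}>0 .$$
So $\sin\phi$ is integrated against a positive decreasing weight, and the last integral is nonnegative.\qed

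\medskip

For the two remaining lemmas we split the curvature into a near part and a far part. Let $g(Y,\alpha)$ be smooth near $Y=0\in\R^N$, with parameters $\alpha$ in a compact set, and assume that $g(0,\alpha)=0$ and $\nabla_Yg(0,\alpha)\ne0$. Set
$$\omega(r,\alpha):=\int_{S^{N-1}}\sgn g(r\theta,\alpha)\,d\theta .$$
The function $g(r\theta,\alpha)/r$ extends smoothly to $r=0$, where it vanishes transversally on an equator. By the implicit function theorem, there is $\rho\in(0,1)$ such that $\omega$ is smooth in $(r,\alpha)$ for $0\le r\le\rho$. Moreover
\begin{equation}\label{om}
\omega(0,\alpha)=0,\qquad\p_r\omega(0,\alpha)=c_N\dv\frac{\nabla g}{|\nabla g|}(0,\alpha),
\end{equation}
with $c_N>0$. With $K_\rho(Y):=|Y|^{-N-\sigma}\chi_{\{|Y|>\rho\}}$ we have
\begin{equation}\label{split}
-\kappa_{\{g>0\}}(0)=\int_0^\rho\omega(r,\alpha)\,r^{-1-\sigma}\,dr+\int_{\R^N}K_\rho\,\sgn g\,dY .
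\end{equation}
The kernel $K_\rho$ has bounded variation, so
\begin{equation}\label{bv}
\|K_\rho(\cdot-Y)-K_\rho\|_{L^1}\le C|Y|,
\end{equation}
with $C$ independent of $\sigma$.

We also use the following symmetry. For $p_0\in\p\C$, choose $O\in O(m)$ with $Op_0''=p_0'$. The isometry $x\mapsto(Ox'',O^{-1}x')$ fixes $p_0$ and changes the sign of every invariant odd function.

\medskip

\noindent{\it Proof of Lemma \ref{L4}.}
The conditions \eqref{deg} hold, since $16/5<13/4$. We first compute the classical curvatures. In $\C$ write
$$|x'|=r\cos(\pi/4-\theta),\qquad|x''|=r\sin(\pi/4-\theta),\qquad0<\theta\le\pi/4 .$$
Then $V_j=r^j\sin2\theta$, and the volume element is a multiple of $r^7\cos^3(2\theta)\,dr\,d\theta$. We have
$$\frac{\nabla V_j}{|\nabla V_j|}=\sin\phi\,e_r+\cos\phi\,e_\theta,\qquad\tan\phi=\frac j2\tan2\theta .$$
Therefore
$$\dv\frac{\nabla V_j}{|\nabla V_j|}=\frac{\sin\phi}r\Big(7-\phi'-\frac{12}j\Big),\qquad\phi'=\frac{4j}{4\cos^22\theta+j^2\sin^22\theta}\in\Big[\frac4j,j\Big].$$
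The bracket is at least $1/20$ for $j=16/5$, and at most $-1/9$ for $j=9/4$. Also $\Delta V_j=(j-2)(j+8)r^{-2}V_j\ge0$ in $\C$.

By scaling, it suffices to check (B1) at points $p\in\C\cap\p B_1$, with $\lambda=1/\eps\ge1$. We apply \eqref{split} in $\R^9$ to
$$g(y,t):=W(p+y)-W(p)-\eps t,\qquad\alpha=(p,\eps)\in\p B_1\times[0,1].$$
For $p\in\C$, the computation above gives
\begin{equation}\label{Hc}
\dv\frac{\nabla g}{|\nabla g|}(0)=\frac{\eps^2\Delta W+|\nabla W|^3\dv(\nabla W/|\nabla W|)}{(\eps^2+|\nabla W|^2)^{3/2}}(p)\ge c\,d(p).
\end{equation}

Choose $p_0\in\p\C\cap\p B_1$ with $|p-p_0|\le C\,d(p)$. By the symmetry above, combined with $t\mapsto-t$, both $\omega$ and the far integral in \eqref{split} vanish at the parameter $(p_0,\eps)$. Hence $|\p_r^2\omega(r,p,\eps)|\le C\,d(p)$. Together with \eqref{om} and \eqref{Hc}, this gives
$$\omega(r,p,\eps)\ge d(p)\,(cr-Cr^2)\qquad\mbox{for }0\le r\le\rho .$$

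The far integral at $(p,\eps)$ equals
$$\int_{\R^{n+1}}K_\rho(y-p,t)\,\sgn\big(W(y)-W(p)-\eps t\big)\,dy\,dt .$$
By \eqref{bv}, replacing $p$ by $p_0$ in the kernel changes it by at most $C\,d(p)$. Replacing $W(p)$ by $0$ changes the integrand only on $\{\eps t\le W(y)\le\eps t+W(p)\}$. By \eqref{vol}, this set has measure at most $C\,d(p)R^{n+1-k}$ in the ball of radius $R$. Summing over dyadic annuli, this second change is also at most $C\,d(p)$. So the far integral is bounded by $C\,d(p)$ in absolute value.

We conclude that
$$-\kappa_{E_{\lambda W}}(p,\lambda W(p))\ge d(p)\Big(\frac{c\,\rho}{1-\sigma}-C\Big),$$
with $c$, $C$ and $\rho$ independent of $p$, $\lambda$ and $\sigma$. This proves (B1) for $\sigma$ close to $1$.

For (B2) we use the same argument in $\R^8$, with $g(y):=V(p+y)-V(p)$. Now the left side of \eqref{Hc} is at most $-c\,d(p)$, and we obtain
$$\kappa_{\{V>V(p)\}}(p)\ge d(p)\Big(\frac{c\,\rho}{1-\sigma}-C\Big).$$
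By scaling, this proves (B2) for $\sigma$ close to $1$.\qed

\medskip

\noindent{\it Proof of Lemma \ref{Lcut}.}
For small $\eps$ the gradient of $V-\eps\zeta$ does not vanish away from the origin, so $\p F$ is smooth there. Let $p\in\p F$ with $0<|p|\le2$. If $\eps=0$, then $F=\C$ and $\kappa_F(p)=0$ by symmetry. Assume that $\eps>0$.

If $|p|\le1/2$, then $V(p)=\eps$. The set $F$ differs from $\{V>\eps\}$ by a subset of $\{0\le V\le\eps\}\setminus B_1$. By \eqref{vol}, this subset contributes at most $C\eps$ to the curvature at $p$. The conclusion follows from (B2).

If $1/2\le|p|\le2$, then $0\le V(p)\le\eps$, so there is $p_0\in\p\C$ with $|p_0|=|p|$ and $|p-p_0|\le C\eps$. We apply \eqref{split} to
$$g(y):=(V-\eps\zeta)(p+y)-(V-\eps\zeta)(p),\qquad\alpha=(p,\eps).$$
By symmetry, both $\omega$ and the far integral vanish at $(p_0,0)$. Since $\omega$ is smooth and vanishes for $r=0$, we get $|\omega(r,p,\eps)|\le C\eps r$. So the near integral is $O(\eps)$. The far integral is $O(\eps)$ by \eqref{bv} and \eqref{vol}, because $F\,\triangle\,\C\subset\{0\le V\le\eps\}$. Thus $|\kappa_F(p)|\le C\eps$.\qed

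\end{document}
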